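\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Anosov}{\operatorname{Anosov}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bd}{\partial_\infty\Gamma}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Deformation spaces associated with Anosov representations}
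\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Anosov representation $\rho\colon\Gamma\to G$ of a hyperbolic group, together with a balanced ideal, determines a closed manifold $M_\rho$ locally modelled on a flag variety $G/Q$. It is a quotient of the complement of a thickened limit set. Small deformations of $\rho$ give small deformations of this structure, but it was not known in general what happens to the structure at the boundary of the Anosov locus.

In this article we prove that it degenerates, as soon as the dimension of $\Gamma$ leaves the thickened limit set with codimension at least two. The manifolds $M_\rho$ therefore fill out whole connected components of the deformation space of $(G,G/Q)$-structures with holonomy in $\Hom(\Gamma,G)$. The theorem holds for all semisimple Lie groups and for hyperbolic groups of any dimension. It applies to every flag domain of a quasi-Hitchin representation into a complex simple group of higher rank.

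In the second part of the paper we prove the estimate on which this rests: the local geometry of $M_\rho$ bounds the eigenvalue gaps of $\rho$ from below. The main tool is a linear isoperimetric inequality for the traces of the domain of discontinuity on certain hypersurfaces of a Schubert cell.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $(G,X)$-structure on a manifold is a way of assembling it from open pieces of a homogeneous space $X$, with gluing maps taken from the Lie group $G$. On a closed manifold, the Ehresmann--Thurston principle identifies small deformations of such a structure with small deformations of its holonomy. Large deformations are much harder to control. For instance, a \emph{Kleinian} structure, that is, a quotient of an open subset of $X$, can cease to be Kleinian along a deformation.

Quasi-Fuchsian groups show both the problem and its remedy. The domain of discontinuity of such a group consists of two discs. The projective structure on the quotient of one disc can be deformed until its holonomy is not even discrete. However, by Bers' simultaneous uniformization theorem, the group cannot degenerate unless the quotient of the \emph{whole} domain does.

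In higher rank, the role of these groups is played by the Anosov representations of Labourie \cite{La} and Guichard--Wienhard \cite{GW}. Let $G$ be a connected semisimple Lie group with finite center and $X=G/Q$ a flag variety. A \emph{balanced ideal} $I$ is a combinatorial datum which selects a union of Schubert varieties $\Th_I\subset X$. Denote by $P$ the stabilizer of $\Th_I$, a parabolic subgroup. Given a $P$-Anosov representation $\rho$ of a torsion-free hyperbolic group $\Gamma$, remove from $X$ one translate of $\Th_I$ for each point of $\bd$. By \cite{GW} and Kapovich--Leeb--Porti \cite{KLP}, what remains is an open set $\Omega_\rho$ whose quotient $M_\rho=\rho(\Gamma)\backslash\Omega_\rho$ is a closed $(G,X)$-manifold.

The diffeomorphism type of $M_\rho$ does not change when $\rho$ moves in the space $\Anosov_P(\Gamma,G)$ of $P$-Anosov representations. Alessandrini--Maloni--Tholozan--Wienhard \cite{AMTW} showed that it is a fiber bundle when $\rho$ is a deformation of a rank one lattice. They view a component of $\Anosov_P(\Gamma,G)$ as a family of geometric structures on one fixed manifold, and one of their motivations is to find a version of Bers' theorem in higher rank. This raises a global question: \emph{can the structure be deformed out of this family?} The answer is easily seen to be no when the component is closed in $\Hom(\Gamma,G)$, as for Hitchin representations. But Anosov components are often not closed, and very little is known about their boundaries.

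\subsection*{Part 1: Deformations of the quotient manifold}

Let $\Gamma$ be a non-elementary hyperbolic group which is the fundamental group of a finite aspherical complex of dimension $d$. Every torsion-free hyperbolic group has such a complex, and one can take for $d$ the cohomological dimension of $\Gamma$, except possibly when the latter is $2$. Our only hypothesis is
\begin{equation}\label{star}
\codim_X \Th_I\ \geq\ d+1, \tag{$*$}
\end{equation}
where dimensions are real. Since $\bd$ has dimension at most $d-1$, it ensures that the set removed from $X$ has codimension at least two.

Write $\Def_\Gamma(M_\rho)$ for the space of $(G,X)$-structures on $M_\rho$ whose holonomy factors through $\Gamma$ (see Section \ref{sub:def}). Our main result is the following.

\begin{introthm}[see Theorem \ref{thm:main}]\label{A}
Assume \eqref{star}, and let $\rho\colon\Gamma\to G$ be $P$-Anosov. Every structure in the connected component of $M_\rho$ in $\Def_\Gamma(M_\rho)$ is of the form $M_{\rho'}$, with $\rho'$ a $P$-Anosov representation. The holonomy map is a homeomorphism from this component onto the connected component of $\rho$ in $\Anosov_P(\Gamma,G)$.
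\end{introthm}

Thus, if a sequence of Anosov representations converges to a representation that is not Anosov, the corresponding structures cannot converge. No irreducibility is assumed, and nothing needs to be known about the topology of $M_\rho$. The condition on the holonomy is often automatic (Proposition \ref{prop:full}), as in the following case.

\begin{introcor}\label{B}
Let $\Gamma$ be a closed surface group and $G$ a complex simple Lie group of rank at least $2$. Let $X$ be any flag variety of $G$, $I$ any balanced ideal, and $\rho$ a $P$-Anosov representation. In the deformation space of all $(G,X)$-structures on $M_\rho$, the component of $M_\rho$ consists exactly of the manifolds $M_{\rho'}$, where $\rho'$ ranges over the component of $\rho$ in $\Anosov_P(\Gamma,G)$.
\end{introcor}

Here are some situations in which these results apply.

\begin{enumerate}
\item {\bf Quasi-Hitchin representations.} By Corollary \ref{B}, the $P$-quasi-Hitchin space accounts for an entire component of geometric structures, although it is not closed in the representation variety. For $G=\mathrm{Sp}(4,\C)$ and $X=\mathrm{Lag}(\C^4)$, the underlying manifold is the $\C\mathbb P^2\#\overline{\C\mathbb P}{}^2$-bundle over the surface found in \cite{AMTW}.

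\item {\bf Rank one lattices.} If $\Gamma$ is a torsion-free uniform lattice in a rank one Lie group, $d$ is the dimension of the symmetric space. Under \eqref{star}, the Anosov deformations of a lattice embedding give a whole component of structures on the fiber bundle of \cite[Theorem 3.1]{AMTW}.

\item {\bf Projective structures.} Take $X=\R\mathbb P^{2m-1}$ or $\C\mathbb P^{2m-1}$, and let $\Th_I$ be a projective subspace of dimension $m-1$. Theorem \ref{A} applies to $P_m$-Anosov representations when $m>d$, respectively $2m>d$.

\item {\bf Conformal structures.} Take $G=\mathrm{SO}_0(p,q)$ with $p<q$, let $X$ be the space of isotropic lines, and let $\Th_I$ be the projectivization of a maximal isotropic subspace. Then \eqref{star} reads $q\geq d+2$. For $p=2$ one gets Lorentzian manifolds of the kind studied by Frances \cite{Fr}. For $p=1$ one gets, among others, the examples of Gromov--Lawson--Thurston \cite{GLT} whose limit set is a wild knot.
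\end{enumerate}

If $G$ is not required to act transitively on the model space, the hypothesis \eqref{star} can always be arranged.

\begin{introcor}\label{C}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, and $P$ any proper parabolic subgroup of $G$ conjugate to its opposite. There is a compact $G$-manifold $X$ such that every connected component of $\Anosov_P(\Gamma,G)$ is homeomorphic, through the holonomy map, to a connected component of $\Def_\Gamma(M)$, for $(G,X)$-structures on some closed manifold $M$.
\end{introcor}

\subsection*{Part 2: Eigenvalue gaps}

The substance of Theorem \ref{A} is a closedness statement, which we derive from an a priori estimate. Let $\lambda$ be the Jordan projection of $G$, let $\Theta$ be the set of simple roots defining $P$, and let $\ell$ be the stable length on $\Gamma$.

\begin{introthm}[see Theorem \ref{thm:gap} and Lemma \ref{lem:bounded}]\label{D}
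Assume \eqref{star}. For every compact set of developing pairs on a closed manifold, there is $\varepsilon>0$ such that each structure $M_\rho$ occurring in this set satisfies
\[\alpha\bigl(\lambda(\rho(\gamma))\bigr)\geq\varepsilon\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma,\ \alpha\in\Theta.\]
\end{introthm}

The inequality survives in the limit, and a theorem of Kassel--Potrie \cite{KP} then shows that the limiting holonomy is Anosov.

The proof is easiest to picture in $\R\mathbb P^{2m-1}$. Each $z\in\bd$ gives a removed subspace of dimension $m-1$. We regard it as the hyperplane at infinity of an affine space $\R^m$, which we cut into parallel hyperplanes, called \emph{slices}. The translates of a fundamental domain cut each slice into pieces, and each piece has volume comparable to that of an ellipsoid containing it. A degree argument shows that a finite union of pieces is covered, up to a null set, by the ellipsoids along its boundary. So the volume of a slice, seen as a measure on $\Gamma$, satisfies a linear isoperimetric inequality. As $\Gamma$ is hyperbolic, this forces the slice to follow the geodesic ray towards $z$. Slices close to one that follows the ray must follow it too. Consequently the interval of slices following the ray grows exponentially, and its growth rate is an eigenvalue gap.

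\subsection{Related works and perspectives}

The openness part of Theorem \ref{A} goes back to Guichard--Wienhard \cite{GW}; see also Davalo \cite{Da}. In \cite[\S11]{GW}, Hitchin components and components of maximal representations are realized as components of deformation spaces. These consist entirely of Anosov representations. The same is true of the components in the closedness theorems of Benoist \cite{Be}, Barbot \cite{Bar} and Beyrer--Kassel \cite{BK}, which rely on convexity.

For complex groups, Dumas--Sanders \cite{DS} proved a local analogue of Bers' theorem. If the limit set has small Hausdorff dimension, then under mild hypotheses all small deformations of the complex manifold $M_\rho$ come from deformations of $\rho$. Corollary \ref{B} is global and needs no bound on Hausdorff dimension, but it concerns only deformations that carry a $(G,X)$-structure. Hart \cite{Ha} studies the topology of the quotients for $\iota$-Fuchsian representations.

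The closest precedents for Theorem \ref{A} are in rank one. For conformal structures one can use quasiconformal maps, see Tukia \cite{Tu} and Izeki \cite{Iz}. Baba \cite{Ba} reproved Bers' theorem by studying pairs of projective structures with equal holonomy. Tholozan \cite{Th} showed that, on closed manifolds locally modelled on a rank one Lie group, the complete structures form a union of components. Our degree argument is a relative of Lebesgue's covering theorem, and the iteration in Proposition \ref{prop:absorb} is the usual absorption trick for a priori estimates.

We do not treat the case $\codim\Th_I=d$, in which the removed set can be a hypersurface. It includes quasi-Fuchsian groups themselves, and surface groups acting on $\R\mathbb P^3$. Our proof of the isoperimetric inequality fails there, and we do not claim that \eqref{star} is necessary.

\subsection*{Outline of the paper}

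Section \ref{sec:anosov} collects the background. In Section \ref{sec:def} we deduce Theorem \ref{A} and its corollaries from the estimate. The second part proves the estimate: we construct the slices in Section \ref{sec:slices}, prove the isoperimetric inequality in Section \ref{sec:volume}, and follow the slices along a geodesic ray in Section \ref{sec:ray}.

\part{Deformations of the quotient of the domain of discontinuity}

\section{Anosov representations}\label{sec:anosov}

\subsection{Definition and properties}

Let $G$ be a connected semisimple real Lie group with finite center, and $G=NAK$ an Iwasawa decomposition. We write $\Delta$ for the simple restricted roots, $W$ for the Weyl group, $w_0$ for its longest element, $N^-=w_0Nw_0^{-1}$, and $\lambda$ for the Jordan projection. For $\Theta\subset\Delta$, let $P_\Theta\supset NA$ be the standard parabolic subgroup whose Levi factor has simple roots $\Delta\setminus\Theta$. Suppose that $P=P_\Theta$ is conjugate to its opposite. Two points of $G/P$ are \emph{transverse} if they form a $G$-translate of the pair $(P,w_0P)$. The points transverse to $P$ are those of $Nw_0P/P$.

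Throughout, $\Gamma$ is a non-elementary hyperbolic group acting freely, simplicially and cocompactly on a contractible simplicial complex $T$ of dimension $d$. We make each simplex regular Euclidean with edges of length $1$. Then $T$ is a proper geodesic hyperbolic space with boundary $\bd$. We write $B(y,R)$ for open balls and $\mathcal N_R(\cdot)$ for open neighborhoods in $T$, and $\ell(\gamma)=\lim_k \dist(y,\gamma^ky)/k$. By Bestvina--Mess \cite{BM}, $\dim\bd\leq d-1$.

\begin{Definition}
A representation $\rho\colon\Gamma\to G$ is \emph{$P$-Anosov} if there is a continuous equivariant map $\xi_\rho\colon\bd\to G/P$ which sends distinct points to transverse points and has the following property. If $\gamma_j\to z_+$ and $\gamma_j^{-1}\to z_-$, then $\rho(\gamma_j)\eta\to\xi_\rho(z_+)$ for all $\eta$ transverse to $\xi_\rho(z_-)$.
\end{Definition}

The set $\Anosov_P(\Gamma,G)$ is open in $\Hom(\Gamma,G)$, and $\xi_\rho(z)$ is continuous in $(\rho,z)$ \cite{GW}. We use the following criterion, which is \cite[Proposition 1.2]{KP} for linear groups and is extended to general $G$ in the last section of that paper.

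\begin{Theorem}[Kassel--Potrie]\label{thm:KP}
A representation $\rho\colon\Gamma\to G$ is $P_\Theta$-Anosov if and only if there are $c,c'>0$ such that $\alpha(\lambda(\rho(\gamma)))\geq c\,\ell(\gamma)-c'$ for all $\gamma\in\Gamma$ and $\alpha\in\Theta$.
\end{Theorem}

\subsection{Domains of discontinuity}

Let $X=G/Q$, with $Q$ a standard parabolic subgroup. For $w\in W/W_Q$, put $x_w=wQ$ and let $X_w=Nx_w$ be the Schubert cell. We need four standard facts about the Bruhat order; see \cite{BT,KLP}.
\begin{itemize}
\item[(S1)] $\overline{X_w}=\bigcup_{u\leq w}X_u$.
\item[(S2)] $\dim X_w+\dim X_{w_0w}=\dim X$.
\item[(S3)] The cell $N^-x_u=w_0X_{w_0u}$ meets $X_w$ only if $u\leq w$, and it meets $X_u$ only at $x_u$.
\item[(S4)] For a simple reflection $s$, the cosets $u$ and $su$ are comparable. If $sw<w$ and $u\leq w$, then $\min(u,su)\leq sw$.
\end{itemize}

A subset $I\subset W/W_Q$ is an \emph{ideal} if it contains every element smaller than one of its elements. It is \emph{balanced} if $w_0I$ is the complement of $I$. From now on we fix a balanced ideal $I$, and set
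\[\Th_I=\bigcup_{u\in I}X_u,\qquad \Theta=\{\alpha\in\Delta\mid s_\alpha I\neq I\},\qquad P=P_\Theta.\]
The compact set $\Th_I$ has stabilizer $P$. Since $I$ and $w_0I$ have the same stabilizer in $W$, the group $P$ is conjugate to its opposite. A representation that is Anosov for a smaller parabolic subgroup is also $P$-Anosov, with the same domain below, so no example is lost by this choice of $P$. \emph{We assume \eqref{star} from now on.}

For $\eta=gP$, put $\Th(\eta)=g\Th_I$. For $n\in N$, balancedness gives
\begin{equation}\label{eq:opposite}
\Th(nw_0P)=n\bigcup_{u\notin I}N^-x_u.
\end{equation}
By (S3), transverse points therefore have disjoint thickenings. For $\rho$ a $P$-Anosov representation, let
\[\Lambda_\rho=\bigsqcup_{z\in\bd}\Th(\xi_\rho(z)),\qquad \Omega_\rho=X\setminus\Lambda_\rho.\]
The compact set $\Lambda_\rho$ depends continuously on $\rho$ in the Hausdorff topology.

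\begin{Theorem}[Kapovich--Leeb--Porti]\label{thm:KLP}
Let $\rho$ be $P$-Anosov.
\begin{enumerate}
\item The action of $\Gamma$ on $\Omega_\rho$ is properly discontinuous and cocompact.
\item Suppose that $\rho_j\to\rho$, $\gamma_j\to z_+$, $\gamma_j^{-1}\to z_-$ and $x_j\to x\in\Omega_\rho$. Then every accumulation point of $\rho_j(\gamma_j)x_j$ lies in $\Th(\xi_\rho(z_+))$.
\end{enumerate}
\end{Theorem}

Part (2) is the accumulation property established in \cite{KLP} for any sequence of $G$ that is contracting on $G/P$. It applies to $\rho_j(\gamma_j)$, with attracting and repelling points $\xi_\rho(z_\pm)$, because the Anosov estimates hold uniformly near $\rho$ (see \cite{GW,BPS}).

The projection $\Lambda_\rho\to\bd$ is continuous, and its fibers are copies of $\Th_I$. By Hurewicz's theorem \cite{HW} and \eqref{star},
\begin{equation}\label{eq:dim}
\dim\Lambda_\rho\leq\dim\Th_I+d-1\leq\dim X-2 .
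\end{equation}
Hence $\Omega_\rho$ is non-empty and connected, and so is $M_\rho=\rho(\Gamma)\backslash\Omega_\rho$.

\subsection{Deformations}\label{sub:def}

Let $M$ be a closed manifold and $\widehat M\to M$ a connected regular cover with deck group $\Gamma$. A \emph{developing pair} $(f,\rho)$ consists of $\rho\in\Hom(\Gamma,G)$ and a $\rho$-equivariant local diffeomorphism $f\colon\widehat M\to X$. These pairs describe the $(G,X)$-structures on $M$ whose holonomy factors through $\Gamma$. They form a metrizable space $\mathcal D$, where the maps $f$ carry the topology of $C^\infty$ convergence on compact sets.

Let $\Def_\Gamma(M)$ be the quotient of $\mathcal D$ by the $\Gamma$-equivariant diffeomorphisms of $\widehat M$. We do not divide by conjugation; all statements are $G$-equivariant. When $M=M_\rho$, the cover is understood to be $\Omega_\rho$. By the Ehresmann--Thurston principle \cite{Go}, the map $(f,\rho)\mapsto\rho$ has a continuous local section through every point of $\mathcal D$.

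\begin{Definition}
A pair $(f,\rho)\in\mathcal D$ is \emph{Anosov} if $\rho$ is $P$-Anosov and $f$ is a diffeomorphism onto $\Omega_\rho$.
\end{Definition}

\section{Deformation space of the quotient}\label{sec:def}

\subsection{General statement}

Theorem \ref{A} is contained in the following.

\begin{Theorem}\label{thm:main}
The Anosov pairs form an open and closed subset of $\mathcal D$. The holonomy maps their image in $\Def_\Gamma(M)$ homeomorphically onto an open and closed subset of $\Anosov_P(\Gamma,G)$.
\end{Theorem}

The first assertion passes to every quotient of $\mathcal D$ by a group of equivariant diffeomorphisms, and in particular to structures up to isotopy. To allow arbitrary holonomies we use the next result.

\begin{Proposition}\label{prop:full}
If $H^1(\widehat M;\R)=0$, then $\Hom(\Gamma,G)$ is open and closed in $\Hom(\pi_1(M),G)$. This holds for $\widehat M=\Omega_\rho$ whenever $\pi_1(X)$ is finite and $\codim\Th_I\geq d+2$.
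\end{Proposition}

\subsection{Proof of the theorems}

Fix a $K$-invariant Riemannian metric on $X$. For $q=gK\in G/K$, let $\dist_q$ be the image of its distance function under $g$.

\begin{Definition}\label{def:bounded}
A $P$-Anosov representation $\rho$ is \emph{$C_0$-bounded} if there are a locally Lipschitz equivariant map $\phi\colon T\to G/K$ and a continuous equivariant map $\pi\colon\Omega_\rho\to T$ such that:
\begin{itemize}
\item[(B1)] $\dist(\phi(y),\phi(y'))\leq C_0(\dist(y,y')+1)$ for all $y,y'\in T$;
\item[(B2)] for $x\in\Omega_\rho$ and $y=\pi(x)$, the $\dist_{\phi(y)}$-ball in $X$ of radius $1/C_0$ about $x$ is contained in $\pi^{-1}(B(y,1))$.
\end{itemize}
\end{Definition}

This property is invariant under conjugation. Note that $\pi$ is proper, because both actions are proper and cocompact. The key result is the following; it is proved in Part \ref{part2}.

\begin{Theorem}\label{thm:gap}
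For every $C_0$ there is $\varepsilon>0$ such that every $C_0$-bounded representation satisfies $\alpha(\lambda(\rho(\gamma)))\geq\varepsilon\,\ell(\gamma)$ for all $\gamma\in\Gamma$ and $\alpha\in\Theta$.
\end{Theorem}

Together with the next lemma, it gives Theorem \ref{D}. We fix a compact set $D\subset\widehat M$ with $\Gamma D=\widehat M$.

\begin{Lemma}\label{lem:bounded}
For every compact $\mathcal C\subset\mathcal D$ there is $C_0$ such that the holonomy of each Anosov pair in $\mathcal C$ is $C_0$-bounded.
\end{Lemma}

\begin{proof}
Since $T$ is contractible, there is a continuous equivariant map $\widehat\pi\colon\widehat M\to T$. Give $\widehat M$ an invariant metric, and choose $\delta>0$ such that $\widehat\pi$ maps each ball of radius $\delta$ into the unit ball about the image of its center. By compactness and the inverse function theorem, there is $\delta'>0$ such that, for all $(f,\rho)\in\mathcal C$ and $m\in D$, the image under $f$ of the $\delta$-ball about $m$ contains the $\delta'$-ball about $f(m)$.

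For an Anosov pair in $\mathcal C$, put $\pi=\widehat\pi\circ f^{-1}$. To define $\phi$, send a fixed set of representatives of the vertex orbits to the base point of $G/K$, and extend by equivariance and by Riemannian barycenters. Then $\phi$ is smooth on each closed simplex. It maps any given compact subset of $T$ into a compact set that does not depend on the pair. This gives (B1). It also shows that the distances $\dist_{\phi(\widehat\pi(m))}$, for $m\in D$, are uniformly comparable to the base distance. So (B2) holds on $f(D)$, and hence everywhere by equivariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with a remark. If $(f,\rho)\in\mathcal D$, $\rho$ is $P$-Anosov and $f(\widehat M)\subset\Omega_\rho$, then $f(\widehat M)=\Omega_\rho$. Indeed, $f$ induces an open map from the compact manifold $M$ to the connected manifold $M_\rho$. Now consider a convergent sequence $(f_j,\rho_j)\to(f,\rho)$ in $\mathcal D$.

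\emph{Openness.} Suppose that $(f,\rho)$ is Anosov. For large $j$, the representation $\rho_j$ is $P$-Anosov and $f_j(D)\subset\Omega_{\rho_j}$, so $f_j(\widehat M)=\Omega_{\rho_j}$. If infinitely many $f_j$ fail to be injective, we get $m_j,m_j'\in D$ and $\gamma_j\in\Gamma$ with
\[m_j\neq\gamma_jm_j',\qquad f_j(m_j)=\rho_j(\gamma_j)f_j(m_j').\]
As $f$ is an embedding, $f_j$ is injective on any given compact set for large $j$. Hence $\gamma_j\to\infty$. By Theorem \ref{thm:KLP}(2), the points $f_j(m_j)$ accumulate on $\Lambda_\rho$. This contradicts $f(D)\subset\Omega_\rho$.

\emph{Closedness.} Suppose that all the pairs $(f_j,\rho_j)$ are Anosov. By Lemma \ref{lem:bounded} and Theorem \ref{thm:gap}, there is $\varepsilon>0$ with $\alpha(\lambda(\rho_j(\gamma)))\geq\varepsilon\,\ell(\gamma)$ for all $j$, $\gamma$ and $\alpha\in\Theta$. The Jordan projection is continuous, so $\rho$ satisfies the same inequalities. By Theorem \ref{thm:KP}, $\rho$ is $P$-Anosov.

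Let $U$ be a neighborhood of $m\in\widehat M$. Since $f$ is a local diffeomorphism, $f_j(U)$ contains a fixed ball about $f(m)$ for all large $j$. This has two consequences. First, $f$ is injective, because the $f_j$ are. Second, $f(m)\notin\Lambda_\rho$, because the ball misses $\Lambda_{\rho_j}$ and $\Lambda_{\rho_j}\to\Lambda_\rho$. By the remark, $(f,\rho)$ is Anosov.

\emph{The holonomy map.} Two Anosov pairs $(f,\rho)$ and $(f',\rho)$ differ by the equivariant diffeomorphism $f^{-1}\circ f'$. So the holonomy is injective on classes of Anosov pairs. By openness and the Ehresmann--Thurston principle it has continuous local inverses, and its image is open. This image is the set of $\rho$ for which $\Omega_\rho$ is equivariantly diffeomorphic to $\widehat M$. As $\widehat M$ varies, these open sets partition $\Anosov_P(\Gamma,G)$, so they are closed as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
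Closedness is clear. Since $\Gamma$ is finitely presented, $\pi_1(\widehat M)$ is the normal closure in $\pi_1(M)$ of finitely many elements $k_i$. Suppose that $h_j\to h$, where $h$ is trivial on $\pi_1(\widehat M)$ and no $h_j$ is. Put $\delta_j=\max_i\|\log h_j(k_i)\|$, which is positive and tends to $0$. Each $k\in\pi_1(\widehat M)$ is a product of conjugates of the $k_i^{\pm1}$, so $\log h_j(k)=O(\delta_j)$. Along a subsequence, $\delta_j^{-1}\log h_j$ converges pointwise to a non-zero homomorphism from $\pi_1(\widehat M)$ to the additive group of $\mathfrak g$. Thus $H^1(\widehat M;\R)\neq0$.

If $\codim\Th_I\geq d+2$, then $\dim\Lambda_\rho\leq\dim X-3$ by \eqref{eq:dim}. By duality $H_2(X,\Omega_\rho;\R)=0$. Hence $H_1(\Omega_\rho;\R)$ injects into $H_1(X;\R)$, which vanishes when $\pi_1(X)$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Here $d=2$ and $X$ is simply connected. By Theorem \ref{thm:main} and Proposition \ref{prop:full}, it suffices to check that $\Th_I$ has complex codimension at least $2$. Otherwise $I$ contains a coset $w_0s_\beta$, where $\beta\in\Delta$ and $s_\beta\notin W_Q$. Then $s_\beta\notin I$, so $s_\beta\not\leq w_0s_\beta$. This means that $w_0s_\beta$ fixes the fundamental weight $\omega_\beta$, that is, $\beta=\omega_\beta-w_0\omega_\beta$. But a simple root of an irreducible system of rank at least $2$ is never dominant.
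\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Write $P=P_\Theta$. There is a real representation $V$ of $G$ on which the logarithm of the ratio between the two largest moduli of eigenvalues of $g$ is $\min_{\alpha\in\Theta}\alpha(\lambda(g))$; see \cite[\S3]{GGKW}. Since $P$ is conjugate to its opposite, $\mathrm{End}(V)$ has the same property. It also carries an invariant quadratic form, the trace form. Complexifying and adding trivial summands gives $\tau\colon G\to\mathrm{SO}(2n+1,\C)$ with $n$ as large as we like. By Theorem \ref{thm:KP}, $\rho$ is $P$-Anosov if and only if $\tau\circ\rho$ is Anosov for the stabilizer $P'$ of an isotropic line.

Let $X$ be the variety of maximal isotropic subspaces of $\C^{2n+1}$. Those containing the given line form the thickening of a balanced ideal, with stabilizer $P'$ and real codimension $2n$. Take $2n>d$. The map $(f,\rho)\mapsto(f,\tau\circ\rho)$ is continuous, so Theorem \ref{thm:main} shows that the pairs with Anosov image form an open and closed set. The argument for the holonomy map is unchanged.
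\end{proof}

\part{Eigenvalue gaps and the geometry of the quotient}\label{part2}

This part is devoted to Theorem \ref{thm:gap}. We fix a root $\alpha\in\Theta$ and write $S=NA$.

\section{Slices of a Schubert cell}\label{sec:slices}

\subsection{Choice of the cell}

\begin{Lemma}\label{lem:cell}
There is $w\notin I$ such that $s_\alpha w<w$ and every $u<w$ belongs to $I$. It has the following properties.
\begin{enumerate}
\item $\overline{X_w}\setminus X_w\subset\Th_I$ and $\dim X_w\geq d+1$.
\item If $\rho$ is $P$-Anosov and $\xi_\rho(z)=P$ for some $z$, then $X_w$ meets $\Omega_\rho$.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $s_\alpha I\neq I$, there are elements $w\notin I$ with $s_\alpha w\in I$. Choose a minimal one. Since $I$ is an ideal, $s_\alpha w<w$. Suppose that $u<w$ and $u\notin I$. By (S4), $\min(u,s_\alpha u)$ belongs to $I$, so $s_\alpha u\in I$. This contradicts minimality.

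The inclusion in (1) follows from (S1). Since $w_0w\in I$, (S2) gives $\dim X_w\geq\codim\Th_I\geq d+1$.

For (2), note that $X_w$ is disjoint from $\Th(\xi_\rho(z))=\Th_I$. For $z'\neq z$ we have $\xi_\rho(z')=nw_0P$ with $n\in N$. By \eqref{eq:opposite}, (S3) and the choice of $w$, the set $\Th(\xi_\rho(z'))$ meets $X_w$ in the single point $nx_w$. So $X_w\cap\Lambda_\rho$ injects continuously into $\bd$, which has dimension less than $\dim X_w$. It cannot contain a closed ball of $X_w$.
\end{proof}

We fix such a $w$, and put $e=\dim X_w-1\geq d$.

\subsection{Coordinates}

Define a character of $S$ by $r(na)=\exp\alpha(\log a)$.

\begin{Lemma}\label{lem:coord}
There are a diffeomorphism $X_w\cong\R\times\R^e$, a smooth positive measure $\vol$ on $\R^e$, and a character $J\colon S\to\R_{>0}$ with the following property. Each $b\in S$ permutes the \emph{slices} $E_t=\{t\}\times\R^e$. It multiplies their volumes by $J(b)$, and differences of first coordinates by $r(b)$.
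\end{Lemma}

\begin{proof}
Because $\alpha$ is simple, a non-zero linear form on the root space $\mathfrak g_\alpha$, extended by zero on the other root spaces, integrates to a homomorphism $\chi\colon N\to\R$. It satisfies $\chi(ana^{-1})=r(a)\chi(n)$. Let $N'=\ker\chi$, and let $u_t$ be a one-parameter subgroup tangent to $\mathfrak g_\alpha$ with $\chi(u_t)=t$.

The stabilizer of $x_w$ in $N$ is connected, and its Lie algebra is a sum of root spaces. Since $s_\alpha w<w$, the space $\mathfrak g_\alpha$ is not one of them. So the stabilizer lies in $N'$, and $nx_w\mapsto\chi(n)$ is a well-defined function on $X_w$. Its zero set $E_0=N'x_w$ is the quotient of a simply connected nilpotent group by a closed connected subgroup. It is thus diffeomorphic to $\R^e$ and has an $N'$-invariant smooth measure. We identify $\R\times E_0$ with $X_w$ by $(t,v)\mapsto u_tv$.

It remains to check the property on generators of $S$. The elements $u_t$ translate the first coordinate. The group $N'$ is normal in $N$, so it preserves each slice and its measure. An element $a\in A$ preserves $E_0$ and normalizes $N'$, so it multiplies the volume of $E_0$ by a constant $J(a)$. Finally, $au_t=u_{r(a)t}\,a$.
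\end{proof}

A \emph{box} will be a subset of $X_w$ of the form $[-R,R]\times\{\|v\|\leq R\}$.

\section{Volume of the slices}\label{sec:volume}

In this section and the next, $\rho$ is a $C_0$-bounded representation, with maps $\phi$ and $\pi$, and $z\in\bd$ is a point with $\xi_\rho(z)=P$. We call a quantity \emph{uniform} if it depends only on $C_0$ and on the fixed data $G,Q,I,T,\alpha,w$ and the coordinates. All constants $c_i$ and $C_i$ are positive and uniform.

Write $\phi(y)=b(y)K$ with $b(y)\in S$, and put $J(y)=J(b(y))$ and $r(y)=r(b(y))$. The logarithm of a positive character of $S\cong G/K$ is Lipschitz. So (B1) gives
\begin{equation}\label{eq:lip}
\Bigl|\log\frac{J(y)}{J(y')}\Bigr|+\Bigl|\log\frac{r(y)}{r(y')}\Bigr|\leq C_1(\dist(y,y')+1).
\end{equation}
Each slice defines a Borel measure on $T$:
\[\mu_t(Y)=\vol\bigl(E_t\cap\pi^{-1}(Y)\bigr).\]

\subsection{Local estimates}

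\begin{Lemma}\label{lem:local}
There are a uniform box $\cB$ and a constant $c_1$ such that, for $x\in E_t\cap\Omega_\rho$ and $y=\pi(x)$:
\begin{enumerate}
\item $x\in b(y)\cB$;
\item $\mu_t(B(y,1))\geq c_1J(y)$;
\item $E_{t'}$ meets $\pi^{-1}(B(y,1))$ whenever $|t'-t|\leq c_1r(y)$.
\end{enumerate}
For every $R$ there is a constant $C(R)$, depending only on $R$ and on uniform data, such that for all $y\in T$:
\begin{enumerate}
\item[(4)] the set $\bigcup_{y'\in B(y,R)}b(y')\cB$ meets each slice in volume at most $C(R)J(y)$, and its first coordinate varies by at most $C(R)r(y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The element $b(y)^{-1}$ preserves $X_w$. It maps the ball in (B2) onto the ball of radius $1/C_0$ about $x'=b(y)^{-1}x$ for the base distance. The first ball misses $\overline{X_w}\setminus X_w$, which lies in $\Lambda_\rho$, and hence so does the second. The points of $\overline{X_w}$ at distance at least $1/C_0$ from $\overline{X_w}\setminus X_w$ form a compact subset of $X_w$. This proves (1).

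As $x'$ lies in the compact set $\cB$, the second ball contains a coordinate neighborhood of $x'$ of uniform size. Applying $b(y)$ and Lemma \ref{lem:coord} gives (2) and (3).

By (B1), the elements $b(y)^{-1}b(y')$ with $y'\in B(y,R)$ lie in a compact subset of $S$ depending only on $R$ and $C_0$. So the set in (4) is contained in the image under $b(y)$ of a box depending only on these data.
\end{proof}

\subsection{The isoperimetric inequality}

\begin{Proposition}\label{prop:iso}
For every finite subcomplex $Y\subset T$, with topological frontier $\partial Y$, and every $t\in\R$,
\[\mu_t(Y)\leq C_2\,\mu_t(\mathcal N_1(\partial Y)).\]
\end{Proposition}

\begin{proof}
Put
\[F=\partial Y\cap\pi(E_t\cap\Omega_\rho),\qquad \mathcal H=E_t\cap\bigcup_{y\in F}b(y)\cB.\]
Let $F_0$ be a maximal subset of $F$ whose points are at mutual distance at least $2$. The unit balls about its points are disjoint. By Lemma \ref{lem:local}(4) and (2),
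\[\vol(\mathcal H)\leq C(2)\sum_{y\in F_0}J(y)\leq\frac{C(2)}{c_1}\,\mu_t(\mathcal N_1(\partial Y)).\]
So it suffices to prove that almost every point of $E_t\cap\pi^{-1}(Y)$ lies in $\mathcal H$.

For $y\in T$, the set $b(y)^{-1}E_t$ is a slice $E_{t(y)}$. Define
\[\kappa\colon T\to E_t\cong\R^e,\qquad \kappa(y)=b(y)\cdot(t(y),0).\]
This map is locally Lipschitz. The frontier $\partial Y$ consists of proper faces of simplices not contained in $Y$, so it has dimension at most $d-1<e$. Therefore $\kappa(\partial Y)$ has measure zero.

Suppose that $p\in E_t\cap\pi^{-1}(Y)$ lies neither in $\kappa(\partial Y)$ nor in $\mathcal H$. By Lemma \ref{lem:local}(1), $\pi(p)\notin\partial Y$. So $p$ belongs to the open subset
\[\mathcal O=X_w\cap\pi^{-1}(\operatorname{int}Y)\subset\R\times\R^e.\]
The set $X_w\cap\pi^{-1}(Y)=\overline{X_w}\cap\pi^{-1}(Y)$ is compact. Hence $\mathcal O$ is bounded, $\pi$ is defined on its closure, and $\pi(\partial\mathcal O)\subset\partial Y$. Write $\mathcal O_{t'}=\mathcal O\cap E_{t'}$. We compute the Brouwer degree of $\kappa\circ\pi$ on $\mathcal O_t$ over $p$ in two ways.

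First, $\kappa\circ\pi$ does not take the value $p$ on $\partial\mathcal O$. By homotopy invariance, $\deg(\kappa\circ\pi,\mathcal O_{t'},p)$ is independent of $t'$. For large $t'$ the set $\mathcal O_{t'}$ is empty, so this degree is $0$.

Second, for $x\in\overline{\mathcal O_t}$ put $y=\pi(x)$ and write $b(y)^{-1}x=(t(y),v)\in\cB$. The formula
\[(x,\theta)\longmapsto b(y)\cdot(t(y),\theta v),\qquad 0\leq\theta\leq1,\]
is a homotopy in $E_t$ from $\kappa\circ\pi$ to the inclusion. If $x$ is on the boundary of $\mathcal O_t$, then $y\in F$, and the track of $x$ stays in $\mathcal H$. So it avoids $p$, and the degree is $1$. This is a contradiction.
\end{proof}

\begin{Corollary}\label{cor:expand}
For every Borel set $Y\subset T$, every $t$ and every integer $k\geq1$,
\[\mu_t(\mathcal N_{4k}(Y))\geq(1+1/C_2)^k\,\mu_t(Y).\]
\end{Corollary}

\begin{proof}
By induction and monotone convergence, we may assume that $k=1$ and that $Y$ is bounded. Let $Y'$ be the union of the closed simplices meeting $\mathcal N_2(Y)$. Then $Y\subset Y'$ and $\mathcal N_1(\partial Y')\subset\mathcal N_4(Y)\setminus Y$. Apply Proposition \ref{prop:iso} to $Y'$.
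\end{proof}

\section{Growth along a geodesic ray}\label{sec:ray}

Let $\sigma\colon[0,\infty)\to T$ be a geodesic ray ending at $z$. Put $J_s=J(\sigma(s))$ and $r_s=r(\sigma(s))$. Let $H_s$ be the closed set of points of $T$ that have a nearest point on the ray in $\sigma([0,s])$. These sets increase with $s$ and exhaust $T$.

By hyperbolicity there is a constant $L$, depending only on $T$, such that every geodesic from $H_s$ to the complement of $H_{s+L}$ passes within distance $L$ of $\sigma(s)$. Consequently, for all $R$,
\begin{equation}\label{eq:half}
\mathcal N_R(H_s)\subset H_{s+L}\cup B(\sigma(s),R+L).
\end{equation}
Passing to the limit, each point of $H_s$ is also joined to $z$ by a ray passing within distance $L$ of $\sigma(s)$.

\subsection{The volume of a half-space}

We first need a bound which is \emph{not} uniform. It will serve only to show that a remainder term tends to zero.

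\begin{Lemma}\label{lem:qual}
For every $t$, the ratio $\mu_t(H_s)/J_s$ is a bounded function of $s$.
\end{Lemma}

\begin{proof}
We claim that there is $\delta>0$, depending on $\rho$, with the following property. If $x\in\Omega_\rho$, $\zeta\in\bd$, and a ray from $\pi(x)$ to $\zeta$ passes within distance $L$ of $y\in T$, then
\[\dist_{\phi(y)}\bigl(x,\Th(\xi_\rho(\zeta))\bigr)\geq\delta.\]
Otherwise, take a sequence of counterexamples $(x_j,\zeta_j,y_j)$ with $\delta\to0$. By equivariance we may assume that $y_j$ is bounded. After extraction, $\zeta_j\to\zeta$ and $x_j\to x\in\Th(\xi_\rho(\zeta))$. Then $\pi(x_j)$ leaves every compact set, and we may assume that it converges to $\zeta'\in\bd$. The rays meet a fixed ball, so $\zeta'\neq\zeta$. Write $x_j=\rho(\gamma_j)x_j'$ with $x_j'$ in a compact subset of $\Omega_\rho$. Then $\gamma_j\to\zeta'$, and Theorem \ref{thm:KLP}(2) gives $x\in\Th(\xi_\rho(\zeta'))$. This is impossible, since the two thickenings are disjoint.

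Apply the claim with $\zeta=z$ and $y=\sigma(s)$. As in Lemma \ref{lem:local}(1), we find a box $\cB_\rho$, independent of $s$, such that $X_w\cap\pi^{-1}(H_s)\subset b(\sigma(s))\cB_\rho$. The lemma follows from Lemma \ref{lem:coord}.
\end{proof}

\begin{Proposition}\label{prop:absorb}
There is a uniform $R$ with the following property. Fix $t$, and put
\[m_s=\frac{\mu_t(H_s)}{J_s},\qquad n_s=\frac{\mu_t(B(\sigma(s),R))}{J_s}.\]
Then, for all $s\geq0$, we have $n_s\leq C(R)$ and
\begin{equation}\label{eq:absorb}
m_s\leq\sum_{k\geq0}2^{-k-1}\,n_{s+kL}.
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{eq:lip}, $J_{s+L}\leq\beta J_s$ for a uniform $\beta\geq1$. By Corollary \ref{cor:expand}, there is a uniform $R_0$ such that $\mu_t(\mathcal N_{R_0}(Y))\geq2\beta\mu_t(Y)$ for all Borel sets $Y$. Put $R=R_0+L$. The bound on $n_s$ follows from Lemma \ref{lem:local}(1) and (4). By \eqref{eq:half},
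\[2\beta\,\mu_t(H_s)\leq\mu_t(H_{s+L})+\mu_t(B(\sigma(s),R)).\]
Dividing by $2\beta J_s$ gives $m_s\leq\frac12m_{s+L}+\frac12n_s$. We iterate this inequality. The remainder $2^{-k}m_{s+kL}$ tends to $0$ by Lemma \ref{lem:qual}.
\end{proof}

\subsection{Slices follow the ray}

Say that the slice $E_t$ is \emph{visible at time $s$} if it meets $\pi^{-1}(B(\sigma(s),R))$. If it is not, then $n_s=0$.

\begin{Lemma}\label{lem:return}
Every slice that meets $\Omega_\rho$ is visible at some time. Moreover, there is a uniform $\tau\geq1$ such that every slice meeting $\pi^{-1}(B(\sigma(s),R+1))$ is visible at some time in $[s+1,s+\tau]$.
\end{Lemma}

\begin{proof}
If $E_t$ meets $\Omega_\rho$, then $m_s>0$ for large $s$. The first assertion then follows from \eqref{eq:absorb}.

Now let $x\in E_t\cap\Omega_\rho$, and suppose that $y=\pi(x)$ lies in $B(\sigma(s),R+1)$. Then $B(y,1)\subset H_{s'}$, where $s'=s+2R+4$. By Lemma \ref{lem:local}(2) and \eqref{eq:lip}, we have $m_{s'}\geq c_2$. Choose $k_0$ with $2^{-k_0}C(R)<c_2$. By \eqref{eq:absorb}, $n_{s'+kL}\neq0$ for some $k<k_0$. So we can take $\tau=2R+4+k_0L$.
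\end{proof}

\begin{Proposition}\label{prop:growth}
There is a uniform $\varepsilon>0$ such that $\liminf_{s\to\infty}\frac1s\log r_s\geq\varepsilon$.
\end{Proposition}

\begin{proof}
Let $U_s$ be the set of $t\in\R$ such that $E_t$ is visible at some time in $[0,s]$. These sets increase with $s$. By Lemmas \ref{lem:cell}(2) and \ref{lem:return}, they are non-empty for $s\geq s_0$, for some $s_0$ which need not be uniform. Take $s\geq s_0$.

Let $t\in U_s$. Applying Lemma \ref{lem:return} repeatedly, we find a time $s'\in[s-\tau,s]$ at which $E_t$ is visible. So there is $x\in E_t\cap\Omega_\rho$ with
\[y=\pi(x)\in B(\sigma(s'),R)\subset B(\sigma(s),R+\tau).\]
By Lemma \ref{lem:local}(1) and (4), this implies
\begin{equation}\label{eq:upper}
\diam U_s\leq C_3\,r_s.
\end{equation}
By Lemma \ref{lem:local}(3) and \eqref{eq:lip}, every slice $E_{t'}$ with $|t'-t|\leq c_3r_s$ meets $\pi^{-1}(B(y,1))$. It therefore meets $\pi^{-1}(B(\sigma(s'),R+1))$, and Lemma \ref{lem:return} gives $t'\in U_{s+\tau}$. Thus $U_{s+\tau}$ contains the $c_3r_s$-neighborhood of $U_s$, and
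\[\diam U_{s+\tau}\ \geq\ \diam U_s+c_3r_s\ \geq\ (1+c_3/C_3)\diam U_s.\]
In particular $\diam U_{s_0+\tau}>0$, and $\diam U_s$ grows at exponential rate at least $\varepsilon=\tau^{-1}\log(1+c_3/C_3)$. By \eqref{eq:upper}, so does $r_s$.
\end{proof}

\subsection{The eigenvalue gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\rho$ be $C_0$-bounded, and let $\gamma\neq1$ have attracting fixed point $z\in\bd$. After conjugating $\rho$, which does not affect $C_0$, the Jordan decomposition reads
\[\rho(\gamma)=a\nu,\qquad a=\exp\lambda(\rho(\gamma)).\]
Here $\nu$ commutes with $a$, and is the product of an elliptic and a unipotent element that commute. Since $\rho$ is $P$-Anosov, all the roots in $\Theta$ are positive on $\log a$. So the attracting fixed point of $\rho(\gamma)$ in $G/P$ is $P$, and $\xi_\rho(z)=P$. We are thus in the setting of Sections \ref{sec:volume} and \ref{sec:ray}.

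Let $\sigma$ be a ray ending at $z$, and $o=\sigma(0)$. The orbits of $\nu$ in $G/K$ grow at most logarithmically. Hence $\phi(\gamma^ko)=a^k\nu^k\phi(o)$ is at distance $O(\log k)$ from $a^kK$, and
\[\log r(\gamma^ko)=k\,\alpha(\log a)+O(\log k).\]
On the other hand, $\gamma^ko$ stays at bounded distance from points $\sigma(s_k)$ with $s_k/k\to\ell(\gamma)$. By \eqref{eq:lip} and Proposition \ref{prop:growth},
\[\alpha\bigl(\lambda(\rho(\gamma))\bigr)=\lim_{k\to\infty}\frac{\log r_{s_k}}{k}\geq\varepsilon\,\ell(\gamma).\]
Taking the least $\varepsilon$ over the finitely many roots $\alpha\in\Theta$ completes the proof.
\end{proof}

\end{document}
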